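\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\begin{document}
\title{Convex varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\pagestyle{plain}
\setcounter{section}{-1}

\section{Introduction}

Let $k$ be an algebraically closed field of any characteristic.
A {\em flag variety} is a quotient $G/P$ of a semisimple group by a
reduced parabolic subgroup. A {\em CP variety} is a nonsingular Fano
variety with nef tangent bundle. A nonsingular projective variety $X$ is
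{\em convex} if $H^1(\proj^1,f^*T_X)=0$ for every $f:\proj^1\to X$. We have
$$\text{flag variety}\ \Longrightarrow\ \text{CP variety}\ \Longrightarrow\
\text{convex and rationally connected}.$$

Over $\mathbb C$, Campana and Peternell \cite{CP} conjectured that the
first implication can be reversed. Pandharipande \cite{Pa} suggested that
both can, and proved this for complete intersections. A recent preprint of
Jiang and Li \cite{JL} establishes the two statements over $\mathbb C$, using
Hodge theory, loop spaces and quantum cohomology. In positive
characteristic the problem is open, see \cite[Question 1.8]{KW}.

\medskip
\noindent{\bf Question.} Is every CP variety over $k$ a flag variety?
\medskip

The answer is known for complete intersections \cite{Fu}, in dimension at
most 3 \cite{Wa}, and for fourfolds of Picard number at least 2 \cite{TW}.

Our main result, Theorem 1, reduces the Question to Picard number 1 in
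every dimension and every characteristic. The proof is independent of
\cite{JL}, where the corresponding step over $\mathbb C$ is a case analysis
supported by computer calculations. In Picard number 1, Theorem 2 proves
homogeneity when the minimal rational curves through each point form a flag
variety, and in particular when their anticanonical degree is at most 3. It
rests on a characterization of $G/B$, Theorem 3. Hence a counterexample of
least dimension would have Picard number 1 and no rational curve of
anticanonical degree less than 4.

We do not settle Picard number 1 in general. Also, Theorem 1 uses the
nefness of $T_X$, while convexity is enough for Theorem 2.

\medskip
The following results will be used. A {\em contraction} is a morphism
$\pi$ of normal projective varieties with $\pi_*\OO=\OO$.

\smallskip\noindent(A)
A rationally chain connected nonsingular projective variety with nef tangent
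bundle is a CP variety. A CP variety is separably rationally connected and
simply connected, and its cone of curves is simplicial. Every face has a
contraction, which is smooth and has CP fibers and target. See
\cite[1.3--1.6]{KW}, and \cite{survey} in characteristic 0.

\smallskip\noindent(B)
A flag variety $Z$ is rigid, $G=\Aut^0(Z)$ is adjoint semisimple, and
$Z=G/P$ with $P$ reduced \cite{De}. So a smooth projective family of flag
varieties over a simply connected base is $E/P$ for a principal $G$-bundle $E$.

\smallskip\noindent(C)
For $G$ reductive, a $G$-bundle on $\proj^1$ is induced from a unique dominant
cocharacter, its {\em type}. In a family, the type is locally constant modulo the
coroot lattice. A family of constant type over a reduced base is \'etale
locally trivial, see \cite{Ra}. On a separably rationally connected nonsingular
projective variety, a vector bundle which is trivial on all rational curves is
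trivial \cite{BdS}. The same follows for $G$-bundles, since $GL_N/G$ is affine.

\smallskip\noindent(D)
Let $Y=H/R$ be a flag variety of Picard number 1, with $H=\Aut^0(Y)$. Let
$F(Y)$ be the variety of lines through a point. Since lines are free, $F(Y)$ has a
smooth projective model over $\mathbb Z$, and we can use the description in
\cite{LM}. It is connected and has no odd cohomology. If the marked root is
long, $F(Y)$ is the flag variety of $R/\Rad R$ marked at the neighboring nodes.
Otherwise $Y$ is a symplectic Grassmannian $SG(j,2l)$ with $2\le j<l$, or
$F_4/P_3$, or $F_4/P_4$. Over $\mathbb C$, $F(F_4/P_4)$ is a hyperplane section
of the spinor tenfold. In particular, $b_2(F(Y))\le 1$ if the marked node is an
end of the Dynkin diagram.

\section{Higher Picard number}

\noindent{\bf Theorem 1.} {\em Suppose all CP varieties over $k$ of Picard number
$1$ and dimension less than $n$ are flag varieties. Then so are all CP
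varieties over $k$ of Picard number at least $2$ and dimension at most $n$.}
\medskip

The idea is to replace a bundle $E/P$ repeatedly by the opposite bundle
$E/P^-$, until the restriction of $E$ to lines becomes very simple. On
cotangent bundles, this replacement is the flop studied by Namikawa \cite{Na}.
The combinatorics is that of rank 2 Weyl groupoids \cite{CH}.

\medskip
\noindent{\em Proof.}
By induction, all CP varieties of dimension less than $n$ are flag varieties.
Call $X$ a {\em counterexample} if it is a CP variety of dimension $n$ and Picard
number $\rho\ge2$ which is not a flag variety. Suppose one exists.

By (A) and (B), a contraction $X\to Y$ with $0<\dim Y<n$ has the form
$$\pi: X=E/P\to Y,$$
where $Y$ and the fiber $Z=G/P$ are flag varieties and $G=\Aut^0(Z)$. Lemmas 3
and 4 below give the following rule.

\smallskip
\noindent$(*)$ {\em If $P'\subset G$ is a parabolic subgroup containing no simple
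factor of $G$, then $E/P'$ is not a flag variety.}
\smallskip

Fix a maximal torus $T\subset P$. Let $f:\proj^1\to Y$, and let $\lambda$ be the
type of $f^*E$. The $T$-fixed points of $Z$ define {\em fixed sections} of
$f^*X$, and these lift to $E/T$. The degrees of $-K_\pi$ on them are the values of
$\lambda$ on a Weyl group orbit of characters. Hence the degrees have sum 0, and all
vanish only if $\lambda=0$. If $-K_\pi$ were nef, $E$ would be trivial by (C), and
$X$ would be $Y\times Z$. Therefore
\begin{equation}\label{notnef}
-K_\pi \text{ is not nef.}
\end{equation}

\step{Step 1: the Picard number is $2$.}
Suppose $\rho\geq3$, and take $Y$ of Picard number 1. If a simple factor of $G$ has two
marked nodes, forgetting one gives a contraction $X\to E/P'$ onto a smaller CP
variety. This contradicts $(*)$. So $Z$ is a product of flag varieties of Picard
number 1.

Any two extremal rays of $X$ are contracted by some such map $X\to Y$. Hence the
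relative canonical class of the contraction of one ray has degree 0 on all the other
rays. This contradicts \eqref{notnef}.

\step{Step 2: rational curves.}
Now $X$ has two elementary contractions,
$$\pi:X=E/P\to Y,\qquad \pi_2:X\to Y_2,$$
with fibers $Z$ and $Z_2$. Let $C_1,C_2\in N_1(X)$ be the classes of lines in $Z$
and $Z_2$. We claim that every rational curve has class in
$\mathbb Z_{\ge0}C_1+\mathbb Z_{\ge0}C_2$.

It suffices to treat a curve $C$ whose class is not a sum of two or more classes of
rational curves. The deformations of $C$ form a proper covering family. They do not
chain connect $X$, since $\rho=2$ \cite[IV.3.13]{Ko}. The quotient by chains
\cite[IV.4.16]{Ko} then supplies a nonzero effective divisor $D$ with $D\cdot C=0$.
As curves of classes $C_1$ and $C_2$ cover $X$, the divisor $D$ is nef. So $C$ is
extremal and lies in a fiber of $\pi$ or $\pi_2$, which proves the claim.

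A line of $Y$ lifts to $X$. By the claim, $\pi_*C_2$ is the class of a line.

\step{Step 3: opposite bundles.}
Let $P^-$ be opposite to $P$, and let $X^*=E/P^-$. By Lemma 1 below, $X^*$ is a CP
variety. By $(*)$, it is again a counterexample. Lemma 1 and $(*)$ also show:
\begin{equation}\label{end}
\text{the fibers of a counterexample are marked at ends of Dynkin diagrams.}
\end{equation}
Indeed, an interior node would give a CP variety $E/P'$ of dimension less than $n$.

The variety $E/(P\cap P^-)$ is an iterated affine bundle over both $X$ and $X^*$.
This identifies the Chow rings of $X$ and $X^*$, and so the spaces $N^1$ and $N_1$. The
rational Chow group of zero-cycles has dimension 1, so the two binary forms
$D\mapsto D^n$ are proportional. The relative canonical classes over $Y$ are
opposite, and $C_1^*=-C_1$.

By Step 2, the lattice $\Lambda=\mathbb ZC_1+\mathbb ZC_2$ is generated by $C_1$ and
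any fixed section over a line. Fixed sections lift to $E/(P\cap P^-)$. Hence $X^*$
defines the same lattice, and
$$C_2^*=C_2+eC_1,\qquad e\in\mathbb Z.$$

Repeat the construction with the other contraction of $X^*$, and similarly with
$\pi_2$. We obtain a doubly infinite sequence of counterexamples. Each of their
extremal line classes is primitive in $\Lambda$ and is orthogonal to a nontrivial zero
of the form $D^n$. So only finitely many classes occur. Choose a Euclidean norm on
$N_1(X)$. After replacing $X$ by another member of the sequence, we may assume that
$C_1$ has the largest norm among these classes. Since $C_2^*\neq -C_2$,
$$|e|\,\|C_1\|=\|C_2^*-C_2\|<2\|C_1\|.$$
Thus $e\le1$.

A fixed section over a line of $Y$ has class $C_2+qC_1$. It is effective on both $X$
and $X^*$, so $0\le q\le e$. The average of $q$ over the fixed sections is the number
$\kappa$ defined by $K_\pi\cdot(C_2+\kappa C_1)=0$. By \eqref{notnef} for $X$ and
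$X^*$, we have $0<\kappa<e$. We conclude that $e=1$, and that over {\em every} line the
fixed sections take exactly the two classes $C_2$ and $C_2+C_1$.

\step{Step 4: a double fibration.}
Let $\omega$ be the fundamental weight of $Z$, and let $\lambda$ be the type of $E$ on
a line. Step 3 says that
$$\langle\lambda,\ \omega-w_0\omega\rangle=1.$$
So $\lambda$ is the fundamental coweight of a simple root which has coefficient 1 in
$\omega-w_0\omega$. By \eqref{end} and the equality $G=\Aut^0(Z)$, the tables of
fundamental weights leave three possibilities for $Z$ and its fixed locus $Z^\lambda$:
\begin{enumerate}
\item[(a)] $Z=\proj^m$ and $Z^\lambda=\proj^{a-1}\sqcup\proj^{b-1}$, with $a+b=m+1$,
\item[(b)] $Z=Q^{2l}$ with $l\ge3$, and $Z^\lambda=\proj^l\sqcup\proj^l$,
\item[(c)] $Z$ is the spinor variety of $D_l$ with $l\ge5$, and $Z^\lambda$ is two
copies of the spinor variety of $D_{l-1}$.
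\end{enumerate}
In each case $\lambda$ is minuscule. The bundle on the line is therefore rigid, and
$\lambda$ is the same for all lines.

Over a line, $X$ embeds in the bundle of lines in
$(W_1\otimes\OO(1))\oplus(W_0\otimes\OO)$, where $W_1$ and $W_0$ are the two weight
spaces of $\lambda$ in the minimal embedding of $Z$. So the sections of class $C_2$
are exactly the constant sections through the component $A=Z\cap\proj(W_1)$ of
$Z^\lambda$. In case (a) we write $A=\proj^{a-1}$. Passing to $X^*$ exchanges $a$
and $b$.

Let $U\to Y$ be the space of pointed lines, with fiber $F=F(Y)$. Let $S\to X$ be the
space of pointed lines of class $C_2$. It is smooth over $X$, with fiber
$\Phi=F(Z_2)$. We have just seen that $S\subset U\times_YX$ is an $A$-bundle over $U$.
Over a point $y\in Y$ we obtain two smooth fibrations
$$F\ \longleftarrow\ S_y\ \longrightarrow\ Z,$$
with fibers $A_u\subset Z$ for $u\in F$, and $\Phi_z\subset F$ for $z\in Z$.

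\step{Step 5: the root of $Y$ is long.}
Write $Y=H/R$ as in (D). Let $L=R/\Rad R$, and consider the $L$-bundle
$\tY=H/\Rad R$ over $Y$. By (D), $U=\tY\times^LF$. We will show that $X$ is also
associated to $\tY$.

First, $z\mapsto\Phi_z$ is a closed embedding $Z\to\Hilb(F)$. The map is not
constant, so it is finite. Its scheme-theoretic fiber through $z$ lies in
$$I_z=\bigcap_{u\in\Phi_z}A_u .$$
In cases (a) and (b), $I_z$ is a linear space. In case (c), it parametrizes the maximal
isotropic subspaces of one family which contain a given isotropic subspace. So $I_z$
is nonsingular and connected. If $z'\in I_z$, then $\Phi_{z'}\supset\Phi_z$, and
equality holds by dimension. Hence $I_z$ is contracted, and is a reduced point.

Next, let $\mathcal M$ be the family of maps $\proj^1\to Y$ given by Lemma 2 below,
with $N$ the index of the coroot lattice of $G$ in the coweight lattice. Let
$f\in\mathcal M$ be general. Then $f^*\tY$ is trivial. We claim that $f^*E$ is also
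trivial. Its type lies in the coroot lattice. If the type is not 0, its value on the
highest root is at least 2, so some fixed section $s$ has $H^1(s^*T_\pi)\ne0$. Since
$H^1(s^*T_X)=0$, the map
$$H^0(s^*T_X)\to H^0(f^*T_Y)$$
is not surjective. But the type is constant near $f$, so by (C) the section $s$ follows
every deformation of $f$. This contradiction proves the claim.

Thus $f^*S\subset F\times Z\times\proj^1$ is smooth over both $F\times\proj^1$ and
$Z\times\proj^1$. Let $h$ be an ample class on $Z$. For $u\in F$, let $S(u)$ be the
$A$-bundle over $\{u\}\times\proj^1$. We integrate $h\cdot c_{top}(T_{f^*S/\proj^1})$
over $f^*S$ by means of the two fibrations:
$$\chi(F)\int_{S(u)}h\cdot c_{top}(T_{S(u)/\proj^1})
=\chi(\Phi)\int_{Z\times\proj^1}h\cdot c_{top}(T_Z)=0 .$$
Here $\chi$ is the topological Euler characteristic, and $\chi(F)>0$. Traces of this
kind also appear in \cite{JL}.

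By (C), a maximal torus of $\Aut^0(A)$ acts fiberwise on $S(u)$ with finitely many
fixed sections. By localization, the integral on the left is the sum of the degrees of
$h$ on these sections. As $h$ is nef, all the degrees are 0. One of the sections has nef
normal bundle. Its deformations sweep out a dense subset of $S(u)$ and are contracted in
$Z$. So $S(u)$ is a constant family of subvarieties of $Z$. Since $u$ was arbitrary,
$f^*S$ is a constant family in $F\times Z$.

Over $\tY$ the bundle $U$ is trivial. The images of the embeddings $Z\to\Hilb(F)$ define
an $L$-equivariant morphism
$$\tY\to\Hilb(\Hilb(F)).$$
We have shown that it is constant on the lifts of a general $f\in\mathcal M$. By Lemma 2
it is constant. Hence $X=\tY\times^LZ$ for an action of $L$ on $Z$. By Lemma 3, $X$ is a
flag variety, a contradiction.

\step{Step 6: the root of $Y$ is short.}
Here we compare Poincar\'e polynomials, as in \cite{Pa}. Write
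$p_V=\sum b_{2i}(V)t^i$, with $\ell$-adic Betti numbers, and
$[a]=1+t+\dots+t^{a-1}$. The two fibrations of $S_y$ have trivial monodromy, and all
cohomology is even. Therefore
\begin{equation}\label{poin}
p_F\,p_A=p_Z\,p_\Phi .
\end{equation}
By \eqref{end} and (D), $b_2(\Phi)\le1$. So if $b_2(F)=2$, then $A$ is a point and
$S=U$. The map $U\to X$ then restricts to a smooth fibration $F\to\proj^m$ with fibers of
positive dimension.

\smallskip
(i) Let $Y=SG(j,V)$. A line through $V_j$ is a flag
$V_{j-1}\subset V_j\subset V_{j+1}\subset V_{j-1}^\perp$. So $F$ is the blow-up of
$\proj(V/V_j)$ along $\proj(V_j^\perp/V_j)$, and $b_2(F)=2$. Its only nontrivial
fibration is the map recording $V_{j-1}$. Thus $U\to X$ contracts the same curves as the
map from $U$ to the variety of isotropic flags $V_{j-1}\subset V_j$, and $X$ is this flag
variety.

\smallskip
(ii) Let $Y=F_4/P_3$. The variety $Y^+=F_4/P_{3,4}$ is a $\proj^1$-bundle over $Y$ and a
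$Q^6$-bundle over $F_4/P_4$. The lines of these quadrics map to lines of $Y$, and
$T_{Y^+/Y}$ has degree $-1$ on them. So they are the unique minimal sections over the lines
of $Y$, and $U$ is a $Q^4$-bundle over $Y^+$. In particular $b_2(F)=2$ and $\chi(F)=12$.
If $F\to\proj^m$ is finite on the fibers $Q^4$, then $m=4$ and 5 divides 12. So these
fibers are contracted, and $X=Y^+$.

\smallskip
(iii) Let $Y=F_4/P_4$. Let $\xi$ be the class of the cotangent line at the marked point.
By (D), $\xi$ generates the numerical Picard group of $F$, and
$$p_F=(1+t^3)\,[7],\qquad -K_F=7\xi .$$
The determinant of the normal bundle of $\Phi$ in $F$ is pulled back from an ample class on
the variety of translates of $A$. Hence
$$-K_\Phi=(7-d)\,\xi|_\Phi,\qquad d\in\mathbb Z_{>0}.$$
In case (a) the ample class is the Pl\"ucker class, so $d$ is the same for $X$ and $X^*$. By
\eqref{end} and (D), the varieties $\Phi$ of dimension 5 or 6 are as follows, where $v_2$ means
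that $\xi$ restricts to $\OO(2)$.
$$\begin{array}{c|ccc|ccccc}
\Phi&\proj^5&Q^5&v_2\proj^5&\proj^6&v_2\proj^6&Q^6&Gr(2,5)&LG(3,6)\\ \hline
-K_\Phi/\xi&6&5&3&7&7/2&6&5&4\\
\chi(\Phi)&6&6&6&7&7&8&10&8
\end{array}$$
The table shows that $p_\Phi\neq[7]$.

In cases (b) and (c), $p_Z/p_A=1+t^c$ with $c\ge3$. Equation \eqref{poin} forces $c=3$ and
$p_\Phi=[7]$, which is excluded.

In case (a), $a=1$ would give $F=\proj^m$. So $a\ge2$, and by symmetry $b\ge2$. By
\eqref{poin}, $p_F$ vanishes at a primitive root of unity of order $m+1\geq 4$. Hence $m+1$ is 6
or 7. If $m+1=6$, evaluation at a cube root of unity gives $a=3$, and again $p_\Phi=[7]$. If
$m+1=7$, then $p_\Phi=(1+t^3)[a]$. This polynomial cannot have a gap, so $a\neq2$. Likewise
$b\ne2$, and we may assume $(a,b)=(4,3)$. Then $\Phi$ has dimension 6 and $\chi(\Phi)=8$. The
corresponding variety for $X^*$ has dimension 5 and the same value of $-K/\xi$. By the table,
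$\Phi=Q^6$ and $Z_2=Q^8$. But $\chi(Q^8)=10$ does not divide $\chi(X)=24\cdot7$.

\smallskip
Every case leads to a contradiction. \qed

\medskip
We now prove the four lemmas. In Lemmas 1, 3 and 4, $G$ is adjoint semisimple and $E$ is a
$G$-bundle on a flag variety $Y$.

\medskip
\noindent{\bf Lemma 1.} {\em Let $G$ be simple and $P$ maximal, and suppose $E/P$ is a CP
variety.
\begin{enumerate}
\item[(i)] $E/P^-$ is a CP variety.
\item[(ii)] If the node of $P$ is not an end of the diagram, then $E/P'$ is a CP variety for some
maximal $P'$ with $\dim G/P'<\dim G/P$.
\end{enumerate}}

\noindent{\em Proof.}
Let $\NN_P=G\cdot\pp^\perp\subset\g^*$, and let $\At=T_E/G$ be the Atiyah bundle:
$$0\to\Omega_Y\to\At^*\to E\times^G\g^*\to0 .$$
The cotangent bundle of $E/P$ is the subbundle of $\pi^*\!\At^*$ lying over $\pp^\perp$. So the
variety of lines in $\Omega_{E/P}$ maps onto the closed set $\Sigma_P$ of lines in $\At^*$ whose
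image lies in $\NN_P$, and the tautological bundles correspond. Therefore
\begin{equation}\label{cone}
T_{E/P}\text{ is nef}\iff\OO(1)\text{ is nef on }\Sigma_P .
\end{equation}
Every $E/P'$ is rationally chain connected. By (A), it is a CP variety whenever
$\NN_{P'}\subset\NN_P$.

The projectivization of $\NN_P$ is the image of a proper morphism over $\mathbb Z$ whose source is
irreducible and flat. So it is enough to check the inclusion in characteristic 0. There $\NN_P$ is
the closure of the Richardson orbit, which depends only on the Levi subgroup \cite[7.1]{CM}. This
proves (i).

For (ii), use the closure order on nilpotent orbits \cite[13.4]{Ca}. In the classical types, take
$P'=P_1$. Its Richardson orbit is that of a root vector in type $A$, of a short root vector in
types $B$ and $C$, and of $e_{\epsilon_1-\epsilon_l}+e_{\epsilon_1+\epsilon_l}$ in type $D_l$. The
nilradical of $P$ contains such an element. In $E_6$, take $P'=P_1$, with orbit $2A_1$. This lies
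below every orbit except $0$ and $A_1$. In $E_7$, $E_8$ and $F_4$, take $G/P'$ to be the adjoint
variety, with orbit $A_2$. This lies below all orbits of dimension at least 84, 166 and 40
respectively. These are the least values of $2\dim G/P$ at interior nodes. \qed

\medskip
Write $Y=H/R$, where $H$ is semisimple, $R$ is reduced, and every simple factor of $H$ acts
nontrivially. As above, let $L=R/\Rad R$ and $\tY=H/\Rad R$. We call $E$ a {\em Levi bundle} if,
for some such presentation of $Y$, it is induced from $\tY$ by a homomorphism $L\to G$.

\medskip
\noindent{\bf Lemma 2.} {\em For each $N\ge1$ there is an irreducible open set
$\mathcal M\subset\operatorname{Hom}(\proj^1,Y)$, containing a map which factors through a degree
$N$ cover of $\proj^1$, such that
\begin{enumerate}
\item[(i)] $f^*\tY$ is trivial for all $f\in\mathcal M$,
\item[(ii)] a morphism from $\tY$ to a separated scheme is constant if it is constant on the lifts
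of the general $f\in\mathcal M$.
\end{enumerate}}

\noindent{\em Proof.}
Choose a dominant element $\mu$ of the coroot lattice of $H$ which is orthogonal to exactly the
simple roots of $L$. All its coefficients in the simple coroots are positive. By smoothing a tree of
lines, we find a rational curve of class $\mu$ in $H/B$. Let $f_0$ be its projection to $Y$,
precomposed with a cover of degree $N$. The bundle $f_0^*\tY$ has a Borel reduction on which all
characters have degree 0, so it is trivial. In the component of $f_0$, let $\mathcal M$ be the open
set where (i) holds.

The lifts to $\tY$ of the members of $\mathcal M$ form an irreducible family, stable under
$H\times L$. Let $J\subset H$ be generated by the elements $g^{-1}g'$, where $g$ and $g'$ lie over the
same lifted curve. The group $J$ is closed and connected, and is normalized by $R$. Its reduced
normalizer is thus a parabolic subgroup $R'\supset R$, and $f_0$ is contracted in $H/R'$. Since all
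coefficients of $\mu$ are positive, $R'=H$. So $J$ is normal and contains $\Rad R$, which gives $J=H$.

A morphism as in (ii) is constant on all the lifted curves by continuity. Its pullback to $H$ is then
invariant under right translation by $J$. \qed

\medskip
\noindent{\bf Lemma 3.} {\em Let $E$ be a Levi bundle, and let $P$ contain no simple factor of $G$. If
$E/P$ is a CP variety, it is a flag variety.}

\medskip
\noindent{\em Proof.}
A simple factor of $G$ to which $L$ maps trivially contributes a direct factor of $E/P$ which is a flag
variety. So we may assume there is none. Let $\mathfrak l^\perp\subset\g^*$ be the annihilator of the
image of $\operatorname{Lie}L$, and let
$$\NN=\mathfrak l^\perp\cap\NN_P .$$
If $\NN=0$, then $\operatorname{Lie}L$ spans every tangent space of $G/P$. In that case $H$ acts
transitively on $E/P$ with reduced stabilizers, and we are done.

The bundle $\tY\times^L\mathfrak l^\perp$ is a subbundle of $\At^*$, namely the annihilator of the image
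of $T_{\tY}/L$. So a line in $\NN$ which is stable under a Borel subgroup $B_L\subset L$ defines a map
$H/B\to\Sigma_P$. By \eqref{cone}, which holds for any $G$ and $P$, the weight of the line is dominant
or antidominant for $H$. But this weight is a combination of the simple roots of $L$, and these omit a
node from every component of the diagram of $H$. Hence the weight is 0.

More generally, let $v\in\NN$ be an eigenvector of a maximal torus $T_L\subset B_L$. The closure of
$B_L\cdot[v]$ contains a $B_L$-stable line. So the weight of $v$ plus a sum of positive roots is 0. The
same holds for the opposite Borel subgroup. Thus every $T_L$-eigenvector in $\NN$ has weight 0.

Suppose $\NN\ne0$. It contains a $B_L$-stable line, whose generator $v$ is fixed by $B_L$ and therefore
by $L$. Choose a simple factor $G_s$ on which $v$ has a nonzero component. This component is an unstable
vector. By \cite{Ke}, the image of $L$ in $G_s$ lies in a proper parabolic subgroup $P'$. Choose a maximal
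torus of $P'$ containing the image of $T_L$.

Every root vector of $\g_s^*$ lies in $\NN_P$, because all root lengths occur in $\pp^\perp$. So the root
vectors of $(\pp')^\perp$ lie in $\NN$, and their roots are trivial on $T_L$. These roots span the rational
character space of the maximal torus. Hence $L$ maps trivially to $G_s$, a contradiction. \qed

\medskip
\noindent{\bf Lemma 4.} {\em Let $P'$ contain no simple factor of $G$. If $E/P'$ is a flag variety, then
$E$ is a Levi bundle.}

\medskip
\noindent{\em Proof.}
The contraction $E/P'\to Y$ is a standard projection of flag varieties. Let $H$ be the product of the simple
factors of $\Aut^0(E/P')$ which act nontrivially on $Y$. The radical of $R$ acts trivially on the fiber. So the
extension of $E$ to the group $G'=\Aut^0(G/P')\supset G$ is induced from a homomorphism $L\to G'$. The
reduction $E$ is given by an $L$-equivariant map $\tY\to G'/G$. The target is affine, so the map is constant by
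Lemma 2. Hence $L$ maps to a conjugate of $G$ and induces $E$. \qed

\section{Picard number one}

Let $X$ be a nonsingular projective variety of Picard number 1. Let $M$ be a proper component of the space of
rational curves on $X$, and assume all its members are free. If $X$ is convex, any component of least degree
will do. Let $U\to M$ be the universal curve, and let $\nu:U\to X$ be the evaluation map, which is smooth.

\medskip
\noindent{\bf Theorem 2.} {\em If the components of the fibers of $\nu$ are flag varieties, then $X$ is a flag
variety. The hypothesis holds whenever the curves have anticanonical degree at most $3$.}
\medskip

Over $\mathbb C$, the first statement is due to Occhetta, Sol\'a Conde and Wi\'sniewski \cite{OSW}, whose plan we
follow. The case of degree 3 is due to Mok \cite{Mo} and Hwang \cite{Hw}.

\medskip
\noindent{\em Proof.}
Let $m$ be the relative dimension of $\nu$. Let $C\subset U$ be a fiber over $M$, with its map $f:C\to X$. The
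fiber of $T_\nu$ at $z\in C$ is
$$H^0(f^*T_X(-z))\,/\,H^0(T_C(-z)).$$
For a nef bundle on $\proj^1$, the kernel of evaluation is a sum of copies of $\OO(-1)$. Hence
\begin{equation}\label{minus}
T_\nu|_C=\OO(-1)^{m}.
\end{equation}

In degree 2 the fibers of $\nu$ are finite. In degree 3, the pullback of $\nu$ by $f$ is a smooth family of curves
over $\proj^1$ with a section of self-intersection $-1$. Genus 1 is excluded by the discriminant. In genus at least
2, a smooth family over $\proj^1$ is trivial \cite{Sz}, so it has no such section. The components of the fibers are
therefore rational, which proves the second statement.

As the Picard number is 1, the curves of $M$ chain connect $X$. They lift to any connected finite \'etale cover and
chain connect it too. If the cover is a flag variety, it has $\chi(\OO)=1$, and so its degree is 1. We may therefore
pass to a cover and assume, by (B), that $U=E/P$ for a $G$-bundle $E$ on $X$, where $G=\Aut^0(G/P)$.

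We claim that $E/B\to U$ is trivial over $C$. The bundle $f^*E$ has a tautological reduction to $P$. Let $\lambda$ be
the type of the associated bundle for the Levi quotient of $P$. It assigns a degree to each root. Grade the roots of
$\g/\pp$ by the total multiplicity of the marked simple roots. Those of level 1 span a split subbundle of $T_\nu|_C$, so
by \eqref{minus} each has degree at most $-1$. A root of level $j$ is a sum of $j$ roots of level 1, and the total degree
is $-m$. So all roots of $\g/\pp$ have degree exactly $-1$. The reflection in any root of the Levi subgroup moves some root
of $\g/\pp$. Hence the roots of the Levi subgroup have degree 0, and the claim follows.

The relative anticanonical algebra of $E/B\to U$ is thus trivial on the fibers of $U\to M$, and descends to $M$. This gives
$E/B$ a smooth $\proj^1$-fibration lifting $U\to M$. Together with the $\proj^1$-fibrations attached to the simple roots of
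$G$, it chain connects $E/B$. By Theorem 3 below, $E/B$ is a flag variety. So is its contraction $X$. \qed

\medskip
\noindent{\bf Theorem 3.} {\em Let $X$ be a nonsingular projective variety with distinct smooth $\proj^1$-fibrations
$\pi_i:X\to X_i$, for $1\le i\le r$. If any two points are joined by a chain of fibers, then $X\cong G/B$ for a semisimple
group $G$.}
\medskip

In characteristic 0, a Fano variety whose elementary contractions are all smooth $\proj^1$-fibrations is $G/B$ by \cite{OSWW}. We
reduce to this result. The reflection group and the chain varieties in Step 1 also come from \cite{OSWW}. Step 2 is modeled on the
Andersen--Haboush description of the Steinberg module, see \cite{BK}.

\medskip
\noindent{\em Proof. Step 1: the root system.}
Let $n=\dim X$. Let $K_i$ be the relative canonical class of $\pi_i$, and $C_i$ the class of a fiber. The $C_i$ span $N_1(X)$ by
\cite[IV.3.13]{Ko}. Let $W$ be the group generated by the reflections
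$$s_i(D)=D+(D\cdot C_i)K_i$$
of $N^1(X)$. By Riemann--Roch for $\pi_i$, the degree $n$ polynomial $\Psi(D)=\chi(X,\OO(D+K_X/2))$ satisfies
$\Psi\circ s_i=-\Psi$. So all the linear forms $wC_i$ divide $\Psi$. As $W$ preserves a lattice, the orbits $WC_i$ are finite. Hence $W$
is finite.

Let $i\ne j$. The normal bundle of a fiber of $\pi_j$ is trivial. So $K_i\cdot C_j<0$ would force $T_{\pi_i}=T_{\pi_j}$. Two reflections
in a finite group with the same root are equal, and we would get $C_i=C_j$ and $\pi_i=\pi_j$. Thus $K_i\cdot C_j\ge0$. The $C_i$ are then
pairwise obtuse for an invariant inner product, and they lie in an open half-space. So they form a basis, and are the simple coroots of a root
system with simple roots $-K_i$. Let $N$ be the number of positive coroots. Since they all divide $\Psi$, we have $N\le n$.

For a word $\mathbf i=(i_1,\dots,i_q)$ and a point $x$, let
$$\Gamma_{\mathbf i}(x)=\{(x_0,\dots,x_q):\ x_0=x,\ \ \pi_{i_j}(x_{j-1})=\pi_{i_j}(x_j)\}.$$
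It is a tower of $\proj^1$-bundles with sections, and maps to $X$ by $x_q$. The degree of $D^q$ on $\Gamma_{\mathbf i}(x)$ is
$\partial_{i_1}\cdots\partial_{i_q}(D^q)$, where $\partial_i=(1-s_i)/(-K_i)$ is the divided difference operator. The degree is 0 unless
$\mathbf i$ is reduced.

Some $\Gamma_{\mathbf i}(x)$ maps onto $X$. After deleting the letters which do not enlarge the image, we have a reduced word of length $n$. So
$n=N$. Since $-K_X\cdot C_i=2$ for all $i$, the class $\delta=-K_X/2$ is the half sum of the positive roots, and
$$\frac{D^n}{n!}=\Psi(D)=\chi(\OO_X)\prod_{\alpha>0}\frac{D\cdot\alpha^\vee}{\delta\cdot\alpha^\vee}.$$
The product equals $\partial_{w_0}(D^n/n!)$, by the leading term of Weyl's dimension formula. So for a reduced word of $w_0$, the degree of
$\Gamma_{\mathbf i}(x)\to X$ times $\chi(\OO_X)$ is 1. These maps are therefore birational.

Choose such a word ending in $i$, drop the last letter, and let $D_i(x)\subset X$ be the image. It is a divisor birational to $X_i$. Appending
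$j\neq i$ gives a word which is not reduced, so $D_i(x)$ is a union of fibers of $\pi_j$. The classes $D_i$ thus form the basis dual to the $C_i$. By
reversing the word, we see that a given point lies on $D_i(x)$ only for $x$ in a proper closed subset. Hence $D_i$ is nef. The cone of curves is
generated by the $C_i$, and $X$ is Fano. In characteristic 0 we are done.

\step{Step 2: Frobenius splitting.}
Let the characteristic be $p>0$, and let $\phi$ be the Frobenius morphism. Put $\mathcal L=\OO((p-1)\sum D_i)$. On a fiber of $\pi_i$, the bundle
$\phi_*\mathcal L$ has a filtration with quotients
$$\phi_*\OO_{\proj^1}(p-1)=\OO_{\proj^1}^{\,p},$$
so it is trivial there. Its pullback to each tower $\Gamma_{\mathbf i}(x)$ is then trivial. One tower is birational to $X$, so $\phi_*\mathcal L$ is trivial.
A nonzero section $\OO_X\to\phi_*\mathcal L$ therefore splits. It factors through $\phi_*\OO_X$, so $X$ is Frobenius split.

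\step{Step 3: lifting.}
By Petrov \cite{Pe}, a Frobenius split nonsingular projective variety satisfies $H^j(\Omega^i\otimes\mathcal A)=0$ for $\mathcal A$ ample and $i+j>n$. Hence
$H^2(T_X)=0$, and nef line bundles have no higher cohomology. So $X$ lifts, with all its line bundles, to a smooth projective scheme $\mathcal X$ over the Witt
vectors. The sections of nef line bundles lift too. Thus the $\pi_i$ lift, and they remain smooth.

The geometric generic fiber is Fano of Picard number $r$, and the $D_i$ remain nef on it. So its elementary contractions are the lifts of the $\pi_i$. By \cite{OSWW},
$$\mathcal X_K\cong(G/B)_K$$
for a split adjoint group $G$, after we pass to a finite extension $\mathfrak o$ of the Witt vectors with fraction field $K$.

\step{Step 4: specialization.}
We compare $\mathcal X$ with $(G/B)_{\mathfrak o}$. Let $\mathcal L_i$ be the lift of $\OO(D_i)$. On $(G/B)_K$, let $\sigma_i$ be the section of $\mathcal L_i$ with no zero on
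the big cell, and let $\sigma_i'$ be its translate by $s_i$. The pencil $\Pi_i=\langle\sigma_i,\sigma_i'\rangle$ is stable under $B^-$, and $\sigma_i'$ vanishes at the base point.

The lattice $\Pi_i\cap H^0(\mathcal X,\mathcal L_i)$ reduces to a pencil on $X$. The nonconstant rational function defined by this pencil is constant along the fibers of $\pi_j$ for
$j\ne i$. It is not constant along the general fiber of $\pi_i$, for then its divisor of zeros would be numerically trivial. So the pencil restricts isomorphically onto
$H^0(\proj^1,\OO(1))$ on the fiber of $\pi_i$ through a general point of $X$.

Lift a general point of $X$ to a section $x$ of $\mathcal X$. Then $x_K$ lies in the big cell. We change the isomorphism of generic fibers by an element of $B^-(K)$, so that $x_K$ is the
base point. Our lattices now have bases consisting of multiples of $\sigma_i$ and $\sigma_i'$. Since $G$ is adjoint, $T(K)$ scales the functions $f_i=\sigma_i'/\sigma_i$ independently. So we
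may assume that the lattices agree, up to scalars, with those of $(G/B)_{\mathfrak o}$.

For a reduced word of $w_0$, and in either model, consider the map
$$\Gamma_{\mathbf i}(x)\dashrightarrow(\proj^1_{\mathfrak o})^n,\qquad (x_j)\mapsto\big(f_{i_1}(x_1),\dots,f_{i_n}(x_n)\big).$$
Near the constant chain, $f_{i_j}$ trivializes the $j$th $\proj^1$-bundle of the tower. So the map is birational on the special fiber, as is the map from $\Gamma_{\mathbf i}(x)$ to the model. On the
generic fiber, the constructions for the two models coincide.

It follows that $\mathcal X\dashrightarrow(G/B)_{\mathfrak o}$ is an isomorphism in codimension 1. Both sides are the Proj of their anticanonical algebras, so it is an isomorphism. \qed

\section{Flag varieties of Picard number two}

All three cases of Step 4 of Theorem 1 occur for actual flag varieties. The table lists examples, with $S_l$ denoting the spinor variety of $D_l$.
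$$\begin{array}{c|c|c|c|c|c|c}
X&Y&\text{case}&Z&A&F&\Phi\\ \hline
A_l/P_{1,2}&\proj^l&\text{(a)}&\proj^{l-1}&\text{point}&\proj^{l-1}&\text{point}\\
F_4/P_{1,4}&F_4/P_1&\text{(a)}&\proj^5&\proj^2&LG(3,6)&Q^3\\
E_6/P_{1,6}&E_6/P_1&\text{(b)}&Q^8&\proj^4&S_5&Q^6\\
D_{l+1}/P_{1,l+1}&Q^{2l}&\text{(c)}&S_l&S_{l-1}&Q^{2l-2}&\proj^{l-1}
\end{array}$$
In the second row, equation \eqref{poin} reads
$$(1+t)(1+t^2)(1+t^3)\cdot[3]=[6]\cdot[4].$$
Here $L=PSp_6$ is a proper subgroup of $G=PGL_6$, and only the Lagrangian planes of $Z$ occur among the $A_u$. So $F$ need not map onto the variety of all translates of $A$, and Step 5 makes no such assumption.

\end{document}
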